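\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\M}{\mathbb{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Kl}{\mathcal{K}}

\title[Oscillations in the prime geodesic theorem]{Large oscillations of the error term in the prime geodesic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F72, 11N37, 11L05}

\begin{document}

\begin{abstract}
Let $E(x):=\Psi(x)-x$ be the error term in the prime geodesic theorem for the modular surface. We prove unconditionally that $E(x)=\Omega_{\pm}(x^{1/2}(\log x)^{1-o(1)})$, which improves Hejhal's bound $\Omega_{\pm}(x^{1/2}(\log\log x)^{1/2})$. For large $X$, oscillations of this size occur in every interval $[X,X+X^{\frac12+\varepsilon}]$, and the mean square of $E(x)$ over every such interval is $\gg X\log X$. The arithmetic part of the proof consists of estimates for moments and correlations of the Haar coefficients of a trigonometric polynomial built from Kloosterman sums. The probabilistic part is a random descent through dyadic intervals that makes greedy choices on a Cantor-like set of scales.
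\end{abstract}

\maketitle

\section{Introduction and results}

For a hyperbolic conjugacy class $P$ of $\mathrm{PSL}_2(\mathbb Z)$, let $NP$ be its norm, and let $\Lambda(P)=\log NP_0$, where $P_0$ is the primitive class of which $P$ is a power. Define
\begin{equation*}
\Psi(x):=\sum_{NP\le x}\Lambda(P)\qquad\text{and}\qquad E(x):=\Psi(x)-x.
\end{equation*}
The prime geodesic theorem states that $E(x)=o(x)$, and it is conjectured that $E(x)\ll x^{\frac12+\varepsilon}$. In the opposite direction, Hejhal~\cite{hejhal1,hejhal2} used the zeros of the Selberg zeta-function to show that
\begin{equation}\label{hejhal}
E(x)=\Omega_{\pm}\big(x^{1/2}(\log\log x)^{1/2}\big).
\end{equation}
As far as we know, this has not been improved. How much larger than $x^{1/2}$ does $E(x)$ really become?

We show that the factor $(\log\log x)^{1/2}$ in \eqref{hejhal} can be replaced by nearly a full power of $\log x$. Put
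\begin{equation*}
\mathcal L(X):=(\log X)\exp\big(-12\sqrt{\log\log X}\,\big).
\end{equation*}

\begin{thm}\label{thm:omega}
If $X$ is large enough, then there are $x_+,x_-\in[X,2X]$ such that
$$
E(x_+)\ge X^{1/2}\mathcal L(X)\qquad\text{and}\qquad E(x_-)\le -X^{1/2}\mathcal L(X).
$$
In particular, $E(x)=\Omega_{\pm}(x^{1/2}(\log x)^{1-\varepsilon})$ for every $\varepsilon>0$.
\end{thm}

Oscillations of this size already take place in very short intervals. Write
$$
\overline E(X,y):=\frac1y\int_X^{X+y}E(x)\,dx.
$$

\begin{thm}\label{thm:short}
Let $0<\varepsilon<1/2$. If $X\ge X_0(\varepsilon)$ and $X^{\frac12+\varepsilon}\le y\le X$, then there are $x_+,x_-\in[X,X+y]$ such that
$$
\pm\big(E(x_\pm)-\overline E(X,y)\big)\ge X^{1/2}\mathcal L(X).
$$
\end{thm}

This is the range of $y$ in which Bykovskii~\cite{bykovskii} proved that $\Psi(X+y)-\Psi(X)\sim y$. It cannot be extended to $y=X^{1/2}$, because consecutive norms near $X$ are about $2X^{1/2}$ apart. In the same range we obtain a lower bound for the mean square.

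\begin{thm}\label{thm:meansquare}
Under the hypotheses of Theorem~\ref{thm:short},
$$
\frac1y\int_X^{X+y}E(x)^2\,dx\ge\frac1y\int_X^{X+y}\big(E(x)-\overline E(X,y)\big)^2\,dx\gg_\varepsilon X\log X.
$$
\end{thm}

Most work on $E(x)$ has been devoted to upper bounds. The Selberg trace formula gives the exponent $3/4$. Up to $\varepsilon$, this was lowered to $35/48$ by Iwaniec~\cite{iwaniec}, to $7/10$ by Luo and Sarnak~\cite{LS}, to $71/102$ by Cai~\cite{cai}, and to $25/36$ by Soundararajan and Young~\cite{SY}. A further improvement was recently given by Acosta Reche~\cite{AR}. Sharpening a result of Cherubini and Guerreiro~\cite{CG}, Balog, Bir\'o, Harcos, and Maga~\cite{BBHM} proved that the mean square of $E$ over $[X,2X]$ is $\ll X^{\frac76+\varepsilon}$.

Our lower bounds come from the multiplicities of the norms rather than from the spectrum. The classes of trace $n\ge3$ have norm
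$$
x_n:=\Big(\frac{n+\sqrt{n^2-4}}2\Big)^2=n^2-2+O(n^{-2}),
$$
and a formula of Kuznetsov and Bykovskii (see \cite[Proposition~2.2]{SY}) states that
\begin{equation}\label{KB}
\Psi(x)=2\sum_{x_n\le x}\sqrt{n^2-4}\,\beta(n),\qquad \beta(n):=L(1,n^2-4),
\end{equation}
where $L(s,n^2-4)$ is the Dirichlet series \eqref{zagier} below. Bogomolny, Leyvraz, and Schmit~\cite{BLS} found heuristically, and Peter~\cite{peter} proved, that these multiplicities have a Fourier expansion with rational frequencies. The coefficient of $\beta$ at a reduced fraction $a/q$ is
\begin{equation}\label{cdef}
c(a/q):=\frac{S(a^2,1;q)}{q^2}\prod_{p\mid q}\Big(1-\frac1{p^2}\Big)^{-1},
\end{equation}
where $S$ is the Kloosterman sum. For a large parameter $Q$, we will see that the increments of $E(x_n)/(2n)$ are well approximated by those of the real periodic function
\begin{equation}\label{Fdef}
F(n)=F(n;Q):=\sum_{2\le q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\frac{c(a/q)}{1-e(-a/q)}\,e(an/q).
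\end{equation}
For any function $f$ on the integers, let $f_j(n):=2^{-j}\sum_{0\le s<2^j}f(n+s)$. The Haar coefficients of $F$ are
\begin{equation}\label{djdef}
d_j(n):=\tfrac12\big(F_{j-1}(n+2^{j-1})-F_{j-1}(n)\big)\qquad(j\ge1).
\end{equation}
We need two facts about them. In the statements, $\M$ denotes the mean of a periodic function of $n$ over a period.

\begin{thm}\label{thm:moments}
Let $Q$ be large and $h=2^{j-1}$. If $\exp(\sqrt{\log Q})\le h\le Q/4$, then
$$
\M\,d_j^2\gg1\qquad\text{and}\qquad \M\,d_j^4\le4\big(\M\,d_j^2\big)^2,
$$
with an absolute implied constant.
\end{thm}

The first inequality rests on a lower bound for the mean square of $S(1,1;q)$ over $q$, due to Xi~\cite{xi}. The second uses Heath-Brown's count of rational points on the Cayley cubic~\cite{HB}.

\begin{thm}\label{thm:products}
There is an absolute constant $C_1$ with the following property. Let $Q\ge16$ and $h=2^{j-1}$, and let $k\ge1$, $K\ge2$, and $\ell\ge h$ be integers such that $(K\ell/h)^{4k^2}\le h$. If $G(n)=d_j(n+s_1)\cdots d_j(n+s_k)$ for some integers $s_1,\dots,s_k$, then
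$$
\M\bigg(\frac1K\sum_{0\le t<K}G(n+t\ell)-\M G\bigg)^2\le(\log Q)^{C_1k^3}K^{-1/12}.
$$
\end{thm}

Theorem~\ref{thm:moments} and orthogonality only produce values of $F$ of size $\sqrt{\log Q}$. To go further, we must make many scales contribute with the same sign, and we must do so in an interval far shorter than the period of $F$. Theorem~\ref{thm:products} makes this possible.

\begin{thm}\label{thm:max}
For every large $Q$ there is a positive integer $J$ with $2^J\le Q^{1/100}$ such that the following holds. If $\I$ is a finite set of consecutive integers with $\log|\I|\ge(\log Q)\exp(0.9\sqrt{\log\log Q})$, then for either choice of sign
$$
\frac1{|\I|}\sum_{n\in\I}\ \max_{0\le s<2^J}\pm\big(F(n+s)-F_J(n)\big)\ge(\log Q)\exp\big(-10.9\sqrt{\log\log Q}\,\big).
$$
\end{thm}

We have not optimized the numerical constants. If one models the Haar coefficients by independent Gaussians of bounded variance, then $E(x)/x^{1/2}$ becomes a branching random walk with about $\log x$ generations, whose maximum has order $\log x$. This heuristic suggests that the exponent of $\log x$ in Theorem~\ref{thm:omega} is the right one. We do not prove any matching upper bound, and our method does not remove the exponential factor from $\mathcal L$.

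Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:lemmas} contains three preliminary lemmas. Theorems~\ref{thm:moments}, \ref{thm:products}, and \ref{thm:max} are proved in Sections~\ref{sec:moments}, \ref{sec:products}, and \ref{sec:max}, respectively. In Section~\ref{sec:main} we return to $E(x)$ and deduce Theorems~\ref{thm:omega}, \ref{thm:short}, and \ref{thm:meansquare}.

\section{Notations and conventions}\label{sec:notation}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. The letter $p$ is reserved for primes, $\tau_k$ is the $k$-fold divisor function, and $\tau=\tau_2$. We identify $\theta\in\mathbb Q/\mathbb Z$ with its representative in $(-\frac12,\frac12]$ and write $q(\theta)$ for its denominator. We set
$$
\gamma(q):=\tau(q)q^{-1/2},
$$
so that $\gamma(qq')\le\gamma(q)\gamma(q')$. The Weil bound $|S(m,1;q)|\le\tau(q)q^{1/2}$ \cite[Corollary~11.12]{IK} and \eqref{cdef} give
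\begin{equation}\label{weil}
|c(\theta)|\le 2\gamma(q)/q\qquad(q=q(\theta)).
\end{equation}
Implied constants in Sections~\ref{sec:moments}--\ref{sec:max} are absolute. In particular, they do not depend on $k$, which will grow with $Q$. In Section~\ref{sec:main} they may depend on the fixed number $\varepsilon$.

\section{Lemmata}\label{sec:lemmas}

The spectrum enters our argument only through the following standard consequence of the trace formula. It is used to pass from Theorem~\ref{thm:short} to Theorem~\ref{thm:omega}.

\begin{lem}\label{lem:trace}
If $w$ is a fixed smooth function supported in $[1,2]$, then for $X\ge1$
$$
\frac1X\int_0^\infty E(x)w(x/X)\,dx\ll_w X^{1/2}.
$$
\end{lem}

\begin{proof}
Let $W(u)=\int_u^\infty w(t)\,dt$ and $v(u)=W(u)-W(2u)$. Then $v$ is smooth and supported in $[\frac12,2]$, and $W(u)=\sum_{i\ge0}v(2^iu)$ for $u>0$. The quantity to be bounded equals $\sum_P\Lambda(P)W(NP/X)-X\int_0^\infty W$. It therefore suffices to show for all $X>0$ that
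\begin{equation}\label{smoothcount}
\sum_P\Lambda(P)v(NP/X)=X\int_0^\infty v(u)\,du+O(X^{1/2}).
\end{equation}
This is trivial for bounded $X$. For large $X$, apply the Selberg trace formula \cite[Theorem~10.2]{iwaniecbook} to
$$
g(u)=2\sinh(|u|/2)\,v(e^{|u|}/X),\qquad \widehat g(t)=\int_{-\infty}^\infty g(u)e^{itu}\,du.
$$
The hyperbolic classes contribute the left side of \eqref{smoothcount}, and the eigenvalue $0$ contributes $\widehat g(i/2)=\int_0^\infty(1-x^{-2})v(x/X)\,dx$. Integration by parts gives $\widehat g(t)\ll X^{1/2}(1+|t|)^{-4}$ for real $t$. For the modular group all other spectral parameters are real, there are $O(T^2)$ of them up to $T$, and the logarithmic derivative of the scattering determinant at $\frac12+it$ is $O(\log(|t|+2))$. Hence the rest of the spectrum contributes $O(X^{1/2})$. The identity, elliptic, and parabolic terms are $\ll|\widehat g(0)|+\int|\widehat g(t)|(1+|t|)\,dt\ll X^{1/2}$.
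\end{proof}

Next we approximate $\beta(n)$ in short intervals. Let $n\ge3$, and write $n^2-4=Dl^2$ with $D>1$ a fundamental discriminant. We quote from \cite[Section~2]{SY} the formulas
\begin{equation}\label{zagier}
L(s,n^2-4)=\sum_{m=1}^\infty\frac{\lambda_m(n^2-4)}{m^s}=L(s,\chi_D)\sum_{uv\mid l}\frac{\mu(u)\chi_D(u)}{u^sv^{2s-1}}
\end{equation}
and (Lemma~2.3 there)
\begin{equation}\label{lambda}
\lambda_m(n^2-4)=\sum_{d^2q=m}\frac1q\sum_{a\bmod q}S(a^2,1;q)e(an/q).
\end{equation}
Note that \eqref{zagier} implies $\beta(n)\ll(\log n)^3$. As in the work of Bykovskii~\cite{bykovskii}, short intervals are accessible because few discriminants behave badly and each one arises from few $n$.

\begin{lem}\label{lem:approx}
For each $0<\alpha\le1$ there is a $\kappa$ with $0<\kappa\le\alpha/100$ such that, if $N$ and $M$ are integers with $N$ large and $N^\alpha\le M\le N$, and $2\le Q\le N^\kappa$, then
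$$
\sum_{N<n\le N+M}\big|\beta(n)-1-\big(F(n)-F(n-1)\big)\big|^2\ll_\alpha MQ^{-1/2}.
$$
\end{lem}

\begin{proof}
Let $Z=N^{\alpha/4}$, $Y=Z^2$, $k=\lceil16/\alpha\rceil$, and $\kappa=\alpha/(20k)$. Partition $(Z,N^3]$ into $O(N^\kappa\log N)$ intervals $(z,z']$ with $z'\le(1+N^{-\kappa})z$. For each of them we have $z^k\ge N^4$, so the large sieve for primitive characters \cite[Theorem~7.13]{IK} gives
$$
\sum_{1<D\le4N^2}\bigg|\sum_{z<m\le z'}\frac{\chi_D(m)}m\bigg|^{2k}\ll z^k\sum_{z^k<m\le(2z)^k}\frac{\tau_k(m)^2}{m^2}\ll(\log N)^{k^2},
$$
where $D$ runs over fundamental discriminants. Thus, apart from $O(N^{8k\kappa})=O(N^{2\alpha/5})$ exceptional $D$, all of the inner sums are at most $N^{-3\kappa}$ in absolute value. A part of one interval contributes $O(N^{-\kappa})$ trivially, and $\sum_{m>z}\chi_D(m)/m\ll D/z$. Hence every non-exceptional $D$ satisfies
\begin{equation}\label{tail}
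\sum_{m>z}\frac{\chi_D(m)}m\ll N^{-\kappa}\qquad\text{for all }z\ge Z.
\end{equation}
Each $D$ arises from $O(\log N)$ integers $n\le2N$, since $(n+l\sqrt D)/2$ is a power of the fundamental unit of $\mathbb Q(\sqrt D)$. So only $O(N^{\alpha/2})$ of these $n$ have exceptional $D$.

Let $\beta_Y(n)=\sum_{m\le Y}\lambda_m(n^2-4)/m$. By \eqref{zagier},
$$
\beta(n)-\beta_Y(n)=\sum_{uv\mid l}\frac{\mu(u)\chi_D(u)}{uv}\sum_{m>Y/(uv^2)}\frac{\chi_D(m)}m.
$$
The inner sum is always $O(\log N)$, so the whole expression is $O(\log^3N)$. The terms with $uv^2>Z$ contribute $O(Z^{-1/2}\tau_3(l)\log N)$. If $D$ is not exceptional, then the other terms contribute $O(N^{-\kappa}\log^2N)$ by \eqref{tail}. Therefore
\begin{equation}\label{firsttruncation}
\sum_{N<n\le N+M}|\beta(n)-\beta_Y(n)|^2\ll MN^{-\kappa}.
\end{equation}

Reducing the fractions in \eqref{lambda}, we get $\beta_Y(n)=\sum_{q(\theta)\le Y}c_Y(\theta)e(\theta n)$, where
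$$
c_Y(a/q)=\sum_{d^2t\le Y/q}\frac{S(a^2t^2,1;tq)}{(dtq)^2}\qquad((a,q)=1).
$$
The sum $S(m,1;q')$ vanishes if $p\mid m$ and $p^2\mid q'$ for some $p$. Together with twisted multiplicativity, this shows that $S(a^2t^2,1;tq)$ equals $\mu(t)S(a^2,1;q)$ if $(t,q)=1$ and is zero otherwise. If we extend the sum to all $d$ and $t$, we thus obtain $c(a/q)$. Since $\sum_{d^2t>z}(dt)^{-2}\ll z^{-1/2}$, the Weil bound yields
$$
c_Y(a/q)-c(a/q)\ll\tau(q)q^{-1}Y^{-1/2}.
$$
By \eqref{Fdef} we have $1+F(n)-F(n-1)=\sum_{q(\theta)\le Q}c(\theta)e(\theta n)$. The dual form of the additive large sieve \cite[Theorem~7.7]{IK} and \eqref{weil} now give
\begin{multline*}
\sum_{N<n\le N+M}\big|\beta_Y(n)-1-F(n)+F(n-1)\big|^2\\
\ll(M+Y^2)\bigg(\sum_{q\le Y}\frac{\tau(q)^2}{qY}+\sum_{q>Q}\frac{\tau(q)^2}{q^2}\bigg)\ll MQ^{-1/2},
\end{multline*}
because $Q\le Y$ and $Y^2\le M$. Combining this with \eqref{firsttruncation} proves the lemma.
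\end{proof}

The last lemma is essentially the lower bound in the case $\nu=2$ of Xi's theorem \cite[Theorem~1.2]{xi}, which builds on work of Fouvry and Michel~\cite{FM}. For completeness we prove the form that we need. We use moduli of the same shape as Xi does, but apply an upper bound sieve where he uses bilinear forms.

\begin{lem}\label{lem:kloosterman}
For all large $R$, we have $\sum_{R<q\le2R}S(1,1;q)^2\gg R^2$.
\end{lem}

\begin{proof}
For $(a,q)=1$ let $\Kl(a;q)=q^{-1/2}S(\overline a^2,1;q)$. This is real, and $\Kl(a;qq')=\Kl(aq';q)\Kl(aq;q')$ when $(q,q')=1$. For odd $p$, the congruence $x+\overline x\equiv y+\overline y\pmod p$ has $2p-4$ solutions, so $\sum_{a=1}^{p-1}S(a,a;p)^2=p^2-2p-1$. Hence, for odd squarefree $m$, the mean of $\Kl(a;m)^2$ over reduced residues $a$ is
$$
\nu(m):=\prod_{p\mid m}\frac{p^2-2p-1}{p(p-1)}\le1.
$$
Let $m$ run through the odd squarefree integers up to $R^{0.01}$. Since $\nu(p)=1+O(1/p)$, we have $W:=\sum_m\nu(m)/m\gg\log R$.

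Consider the integers $q=mp_1p_2p_3\in(R,2R]$ with $R^{0.30}<p_1\le R^{0.31}$ and $R^{0.32}<p_2\le R^{0.33}$. Then $R^{0.35}<p_3\le2R^{0.38}$, so the factorization is unique, and
\begin{equation}\label{factor}
\Kl(1;q)^2=\Kl(p_1p_2p_3;m)^2\prod_{i=1}^3\Kl(q/p_i;p_i)^2.
\end{equation}
Give $q$ the weight $\Kl(p_1p_2p_3;m)^2$. Fix $p_1$ and $p_2$, put $V=R/(p_1p_2)$, and sort $p_3$ into residue classes modulo $m$. The Bombieri--Vinogradov theorem \cite[Theorem~17.1]{IK}, applied in each dyadic range of $m$, shows that the weight of the corresponding $q$ is
$$
\sum_m\nu(m)\int_{V/m}^{2V/m}\frac{dt}{\log t}+O\Big(\frac V{\log^2R}\Big)\gg\frac{VW}{\log R}.
$$
Summing over $p_1$ and $p_2$, we find that the total weight is $\gg RW/\log R$.

Now fix a small $\eta>0$. By Katz~\cite{katz}, the numbers $p^{-1/2}S(b,1;p)$ with $1\le b<p$ become equidistributed for the measure $\frac1{2\pi}\sqrt{4-t^2}\,dt$ as $p\to\infty$. So, for large $p$, at most $2\eta p$ reduced classes $a$ satisfy $|\Kl(a;p)|<\eta$. Suppose that $q=mpn$, where $p$ is one of the $p_i$ and $|\Kl(mn;p)|<\eta$. Then $n\le2R/(mp)$, and $n$ has no prime factor below $R^{0.3}$. Since $R/(mp)^2\gg R^{0.22}$, Selberg's sieve \cite[Chapter~3]{HR} shows that each reduced class modulo $mp$ contains $\ll R/(mp\,\varphi(mp)\log R)$ such $n$. The weight of $q$ depends only on $n$ modulo $m$, while the condition on $\Kl(mn;p)$ depends only on $n$ modulo $p$. Thus these $q$ have total weight
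$$
\ll\sum_m\ \sum_{R^{0.3}<p\le2R^{0.38}}\frac{\varphi(m)\nu(m)\cdot\eta p\cdot R}{mp\,\varphi(mp)\log R}\ll\frac{\eta RW}{\log R},
$$
with absolute implied constants. If $\eta$ is small enough, then the remaining $q$ have total weight $\gg R$. By \eqref{factor}, it follows that $\sum_{R<q\le2R}\Kl(1;q)^2\gg\eta^6R$.
\end{proof}

\section{The mean square and fourth moment of \texorpdfstring{$d_j(n)$}{dj(n)}}\label{sec:moments}

We begin with some estimates that are also needed in later sections. Let $j\ge1$ and $h=2^{j-1}$. By \eqref{Fdef} and \eqref{djdef}, we have $d_j(n)=\sum_\theta b(\theta)e(\theta n)$, where $\theta$ runs over the fractions with $2\le q(\theta)\le Q$, $b(-\theta)=\overline{b(\theta)}$, and
\begin{equation}\label{bformula}
|b(\theta)|=\frac{|c(\theta)|}{2h}\,\frac{\sin^2(\pi h\theta)}{\sin^2(\pi\theta)}.
\end{equation}
Hence \eqref{weil} gives
\begin{equation}\label{bbound}
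|b(\theta)|\le\frac{\gamma(q)}q\min\Big\{h,\frac1{h\theta^2}\Big\}\qquad(q=q(\theta)).
\end{equation}
Given $R\ge1$, call $\theta$ \emph{typical} if $1/R\le h|\theta|\le R$. We sum \eqref{bbound} over nonzero numerators, comparing with an integral and using $\sum_{a>A}a^{-2}\le2/A$ for $A>0$. This yields
\begin{equation}\label{mass}
\sum_{q(\theta)=q}|b(\theta)|\le4\gamma(q)\qquad\text{and}\qquad\sum_{\substack{q(\theta)=q\\\theta\text{ not typical}}}|b(\theta)|\le\frac{6\gamma(q)}R.
\end{equation}

In particular, $\sum_\theta|b(\theta)|\le Q$ for large $Q$. If $G$ is a product of $k$ translates of $d_j$, then its frequencies have denominators at most $Q^k$. Summing geometric series, we deduce for large $Q$ and any finite set $\I$ of consecutive integers that
\begin{equation}\label{transfer}
\bigg|\frac1{|\I|}\sum_{n\in\I}G(n)-\M G\bigg|\le\frac{Q^{2k}}{|\I|}.
\end{equation}

Call a tuple $(q_1,\dots,q_{2k})$ of positive integers at most $Q$ \emph{admissible} if every prime that divides one entry divides at least two. If $\theta_1+\dots+\theta_{2k}=0$ in $\mathbb Q/\mathbb Z$, then the denominators form an admissible tuple. This observation is familiar from the work of Montgomery and Vaughan~\cite{MV} on reduced residues. Given an admissible tuple, let $t_i$ be the largest divisor of $q_i$ composed of primes $p$ with $p^3\mid q_1\cdots q_{2k}$. Every other prime factor of the product divides exactly two entries, each exactly once. Thus
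\begin{equation}\label{decomposition}
q_i=t_i\prod_{l\ne i}u_{il},\qquad u_{il}=u_{li},
\end{equation}
where $t:=t_1\cdots t_{2k}$ is cube-full, and the $u_{il}$ with $i<l$ are squarefree, pairwise coprime, and coprime to $t$.

\begin{lem}\label{lem:admissible}
If $Q\ge16$ and $k\ge1$, then
$$
\sum_{(q_1,\dots,q_{2k})\ \mathrm{admissible}}t^{1/10}\,\gamma(q_1)\cdots\gamma(q_{2k})\le(\log Q)^{O(k^3)}.
$$
\end{lem}

\begin{proof}
By \eqref{decomposition}, the sum is at most
$$
\bigg(\sum_{u\le Q}\frac{\tau(u)^2}u\bigg)^{k(2k-1)}\sum_{t\text{ cube-full}}\frac{\tau_{4k}(t)}{t^{2/5}}.
$$
The sum over $u$ is at most $(1+\log Q)^4$. The sum over $t$ is an Euler product. Its factor at $p\ge(8k)^{5/2}$ is at most $1+2(4k)^3p^{-6/5}$, since $\tau_{4k}(p^a)\le(4k)^a$. Its factor at any smaller $p$ is at most $(1-p^{-2/5})^{-4k}=\exp(O(kp^{-2/5}))$. Hence the product is $\exp(O(k^3))$.
\end{proof}

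\begin{proof}[Proof of Theorem~\ref{thm:moments}]
If $2h<q\le4h$, then \eqref{cdef} and \eqref{bformula} give $|b(1/q)|\gg|S(1,1;q)|/h$. So Parseval's identity and Lemma~\ref{lem:kloosterman} imply $\M\,d_j^2=\sum_\theta|b(\theta)|^2\gg1$.

For the fourth moment, we start from
$$
\M\,d_j^4\le\sum_{\theta_1+\dots+\theta_4=0}|b(\theta_1)\cdots b(\theta_4)|.
$$
The quadruples in which two entries sum to zero contribute at most $3(\M\,d_j^2)^2$. Take $R=h^{1/25}$. By \eqref{mass} and Lemma~\ref{lem:admissible}, the quadruples with an entry that is not typical contribute at most $(\log Q)^{O(1)}/R$. The same holds for those with some $q_i:=q(\theta_i)>hR$, because $\theta_i$ is determined by the other three entries and $|b(\theta_i)|\le\gamma(q_i)/R$ by \eqref{bbound}.

In the remaining quadruples, $\theta_i=a_i/q_i$ with $0<|a_i|\le R^2$ and $h/R\le q_i\le hR$. Therefore $|b(\theta_i)|\ll R^2h^{-1/2}$. Also, the $\theta_i$ sum to zero as real numbers, since $4R/h<1$. Fix the numerators, in $O(R^8)$ ways. The nonzero integers $y_i=a_1a_2a_3a_4/\theta_i$ satisfy $|y_i|\le hR^7$ and
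\begin{equation}\label{cayley}
\frac1{y_1}+\frac1{y_2}+\frac1{y_3}+\frac1{y_4}=0,\qquad y_i+y_l\ne0\quad(i\ne l).
\end{equation}
Heath-Brown~\cite{HB} proved that \eqref{cayley} has $O(Y\log^6Y)$ primitive solutions with all $|y_i|\le Y$. It thus has $O(Y\log^7Y)$ solutions in all, which is $O(hR^8)$ in our case. So the remaining quadruples contribute $\ll R^8\cdot hR^8\cdot R^8h^{-2}=1/R$. Altogether,
$$
\M\,d_j^4\le3\big(\M\,d_j^2\big)^2+(\log Q)^{O(1)}h^{-1/25}.
$$
The last term tends to zero as $Q\to\infty$, and the theorem follows because $\M\,d_j^2\gg1$.
\end{proof}

\section{Averages of products of translates of \texorpdfstring{$d_j(n)$}{dj(n)}}\label{sec:products}

Here we prove Theorem~\ref{thm:products}. Put $R=K^{1/12}$ and $V=K\ell/h$, so that $V\ge K\ge2$ and $V^{4k^2}\le h$. By Parseval's identity, the mean square in the theorem is at most
\begin{equation}\label{parseval}
\sum_{\substack{\theta_1+\dots+\theta_{2k}=0\\ \theta:=\theta_1+\dots+\theta_k\ne0}}|b(\theta_1)\cdots b(\theta_{2k})|\,\min\Big\{1,\frac1{K^2\|\ell\theta\|^2}\Big\}.
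\end{equation}
Factor the denominators $q_i=q(\theta_i)$ as in \eqref{decomposition}. By \eqref{mass} and Lemma~\ref{lem:admissible}, each of the following classes of terms contributes at most $(\log Q)^{O(k^3)}K^{-1/12}$: those with $\|\ell\theta\|>K^{-1/2}$, those in which some $\theta_i$ is not typical, and those with $t>K$.

Consider any other term. Then $0<\|\theta\|\le kR/h$, so $q(\theta)\ge h/(kR)$. On the other hand, $q(\theta)$ divides both $q_1\cdots q_k$ and $q_{k+1}\cdots q_{2k}$, and hence divides $t\prod_{i\le k<l}u_{il}$. If all of these $u_{il}$ were less than $V$, then we would have $h\le kRKV^{k^2}\le V^{3k^2}$, which is false. By symmetry, at the cost of a factor $k^2$, we may therefore assume that
$$
u:=u_{1,k+1}\ge V.
$$

Dividing $q_1$ and $q_{k+1}$ by $u$ leaves an admissible tuple $(q_1',\dots,q_{2k}')$. Fix this tuple and $\theta_2,\dots,\theta_k$, and write $v=q_1'$ and $\eta=\theta_2+\dots+\theta_k$. Then $\theta_1$ has denominator $uv$ and belongs to the set
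$$
\mathcal A:=\big\{x\in\mathbb R:\ 1/R\le h|x|\le R,\ \ \|\ell(x+\eta)\|\le K^{-1/2}\big\},
$$
which does not depend on $u$. Define
$$
\nu(u):=\frac h{uv}\,\#\Big\{a\in\mathbb Z:\ \frac a{uv}\in\mathcal A\Big\},
$$
and note that $\nu(u)\le2R$ because $0\notin\mathcal A$. By \eqref{bbound}, the sum of $|b(\theta_1)|$ over the possible $\theta_1$ is at most $\gamma(u)\gamma(v)\nu(u)$. We sum over $\theta_{k+1},\dots,\theta_{2k}$ by means of \eqref{mass}, retaining only the conditions on their denominators. This produces a second factor $\gamma(u)$. We claim that, uniformly in $v$ and $\eta$,
\begin{equation}\label{claim}
\sum_{V\le u\le Q}\gamma(u)^2\nu(u)\ll(\log Q)^9K^{-1/12}.
\end{equation}
Granting this, we sum over $\theta_2,\dots,\theta_k$ by \eqref{mass}, and then over the tuples $(q'_1,\dots,q'_{2k})$ by Lemma~\ref{lem:admissible}. The remaining terms of \eqref{parseval} then contribute at most $(\log Q)^{O(k^3)}K^{-1/12}$, as required.

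To prove \eqref{claim}, let $U\ge V$, and count the pairs $(a,u)$ with $U\le u<2U$ and $a/(uv)\in\mathcal A$. Since $0<|a|\le2RUv/h$, there are $O(RUv/h)$ choices of $a$. The set $\mathcal A$ is a union of $O(R\ell/h)$ intervals of length at most $2K^{-1/2}/\ell$. If $a/(uv)$ and $a/(u'v)$ lie in the same one, then
$$
\frac{2K^{-1/2}}\ell\ge\Big|\frac a{uv}\Big|\frac{|u-u'|}{u'}\ge\frac{|u-u'|}{2URh}.
$$
So each choice of $a$ and of an interval allows $O(1+URhK^{-1/2}/\ell)$ values of $u$. It follows that
$$
\sum_{U\le u<2U}\frac{\nu(u)}u\ll\frac h{U^2v}\cdot\frac{RUv}h\cdot\frac{R\ell}h\Big(1+\frac{URh}{K^{1/2}\ell}\Big)=\frac{R^2\ell}{hU}+\frac{R^3}{K^{1/2}}\ll\frac{R^3}{K^{1/2}}.
$$
By the Cauchy--Schwarz inequality, the left side of \eqref{claim} is at most
$$
\bigg(2R\sum_{u\le Q}\frac{\tau(u)^4}u\bigg)^{1/2}\bigg(\sum_{V\le u\le Q}\frac{\nu(u)}u\bigg)^{1/2}\ll(\log Q)^9R^2K^{-1/4}.
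$$
This is \eqref{claim}, and Theorem~\ref{thm:products} is proved.

\section{The maximum of \texorpdfstring{$F(n)$}{F(n)}}\label{sec:max}

We turn to Theorem~\ref{thm:max}. As in the classical nested interval argument for lacunary series, we would like to bisect an interval repeatedly and keep the half on which $\pm F$ has the larger average. Each such step gains the absolute value of a Haar coefficient. The difficulty is that our choices might lead into a sparse set on which all later coefficients are small. To prevent this, we interleave the greedy steps with runs of random steps, chosen so that the averaging in each run outweighs the bias of the greedy steps just before it.

Let $r$ be the largest integer with $2^{r(r+11)}\le\log Q$. We assume throughout that $Q$, and hence $r$, is large. Put
$$
B=2^r,\qquad k=4B,\qquad J=B^{r+10},\qquad g_i=B^{i+4}\quad(1\le i\le r).
$$
Then
\begin{equation}\label{parameters}
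B^{r+11}\le\log Q<2^{12}B^{r+13}\qquad\text{and}\qquad B\le\exp\big(0.833\sqrt{\log\log Q}\,\big).
\end{equation}
In particular, $2^J\le Q^{1/100}$, and the hypothesis on $\I$ gives $|\I|\ge Q^{4k}$.

Define words in the letters $\mathsf G$ (greedy) and $\mathsf R$ (random) by
$$
\mathbf w_0=\mathsf G,\qquad\mathbf w_i=\big(\mathsf R^{g_i}\,\mathbf w_{i-1}\big)^B\quad(1\le i\le r),
$$
where exponents denote repetition. By induction, $\mathbf w_i$ has length $iB^{i+5}+B^i$ and contains the letter $\mathsf G$ exactly $B^i$ times. So the length $m$ of $\mathbf w_r$ is at most $B^{r+6}$, and
\begin{equation}\label{depth}
4k^2m\le J/2\le J-m.
\end{equation}
Attach the letters of $\mathbf w_r$, from left to right, to the levels $j=J,J-1,\dots,J-m+1$.

Fix the sign $\pm$, and define a Markov chain $n_J,n_{J-1},\dots,n_{J-m}$ by choosing $n_{j-1}\in\{n_j,n_j+2^{j-1}\}$ as follows. If level $j$ is random, each choice has probability $1/2$. If level $j$ is greedy, take the choice that makes $\pm F_{j-1}(n_{j-1})$ larger, and take $n_j$ in case of a tie. Let $\mathbf E_n$ denote expectation when $n_J=n$. The two possible values of $F_{j-1}(n_{j-1})$ are $F_j(n_j)-d_j(n_j)$ and $F_j(n_j)+d_j(n_j)$. Moreover, $F_{J-m}(n_{J-m})$ is an average of values $F(n+s)$ with $0\le s<2^J$. Hence
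\begin{equation}\label{gain}
\max_{0\le s<2^J}\pm\big(F(n+s)-F_J(n)\big)\ge\sum_{j\text{ greedy}}\mathbf E_n|d_j(n_j)|.
\end{equation}

\begin{lem}\label{lem:level}
For every greedy level $j$, we have $\displaystyle\frac1{|\I|}\sum_{n\in\I}\mathbf E_n|d_j(n_j)|\gg1$.
\end{lem}

\begin{proof}
Let $h=2^{j-1}$ and $\sigma^2=\M\,d_j^2$. Since $2^{J/2}\le h\le2^J$, Theorem~\ref{thm:moments} applies. Define
$$
\xi:=\frac34\Big(\frac{d_j}\sigma\Big)^2-\frac1{16}\Big(\frac{d_j}\sigma\Big)^4,\qquad Y_0:=\xi-\M\xi.
$$
Then $\sigma\gg1$ and $\frac12\le\M\xi\le\frac34$. The inequality $u(u-1)^2(u+2)\ge0$ with $u=|d_j|/(2\sigma)$ says that $|d_j|\ge\sigma\xi$. It is therefore enough to prove that
\begin{equation}\label{goal}
\frac1{|\I|}\sum_{n\in\I}\big|\mathbf E_nY_0(n_j)\big|\le\frac18.
\end{equation}

In the recursive construction of $\mathbf w_r$, the letter at level $j$ lies in a nested sequence of copies of $\mathbf w_0,\mathbf w_1,\dots,\mathbf w_r$. Let $j_i$ be the level of the first letter of the copy of $\mathbf w_i$, so that $j=j_0<j_1<\dots<j_r=J$. For $1\le i\le r$, define operators on real functions on $\mathbb Z$ by
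\begin{align*}
T_iY(n)&:=\text{the expectation of }Y(n_{j_{i-1}})\text{ for the chain started at }n_{j_i}=n,\\
A_iY(n)&:=\text{the average of }Y(n+t2^{j_{i-1}})\text{ over }0\le t<2^{g_i},\\
U_iY(n)&:=\text{the average of }Y(n+t2^{j_{i-1}+g_i})\text{ over }0\le t<2^{j_i-j_{i-1}-g_i}.
\end{align*}
The passage from $n_{j_i}$ to $n_{j_{i-1}}$ consists of a possibly empty initial part, containing at most $B^i$ greedy steps, followed by $g_i$ random steps. These last steps act as $A_i$. Each endpoint of the initial part is reached by a unique path, so its probability is at most $2^{B^i}$ times its weight in $U_i$. The Cauchy--Schwarz inequality thus gives the pointwise bound
\begin{equation}\label{domination}
(T_iY)^2\le2^{B^i}U_i\big((A_iY)^2\big).
\end{equation}
The right side no longer involves the greedy choices. Accordingly, we define recursively
$$
W_i:=U_i\big((A_iY_{i-1})^2\big),\qquad\mu_i:=\M W_i=\M(A_iY_{i-1})^2,\qquad Y_i:=W_i-\mu_i.
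$$

Say that a function has \emph{type} $(a,L)$ if it is a linear combination of products of at most $a$ translates of $d_j$, the empty product included, with coefficients whose absolute values sum to at most $L$. Then $Y_0$ has type $(4,C_2-1)$ for an absolute constant $C_2\ge2$. We claim for $1\le i\le r$ that $W_i$ and $Y_i$ have type $(2^{i+2},C_2^{2^i}-1)$, and that
\begin{equation}\label{mubound}
\mu_i\le2^{-4B^i}.
\end{equation}
Indeed, suppose that $Y_{i-1}$ has the stated type. Apply Theorem~\ref{thm:products} to each nonempty product in it, with $K=2^{g_i}$ and $\ell=2^{j_{i-1}}$. This is permitted by \eqref{depth}, since each product has at most $k$ factors, $K\ell\le2^J$, and $\ell\ge h\ge2^{J-m}$. As $\M Y_{i-1}=0$, Minkowski's inequality gives
$$
\mu_i\le C_2^{2^i}(\log Q)^{C_1k^3}2^{-g_i/12}\le\exp\big(O(r^2B^3)\big)\,2^{-B^{i+4}/12}.
$$
This implies \eqref{mubound} for large $r$. Averaging over translates preserves type, and $(C_2^{2^{i-1}}-1)^2+1\le C_2^{2^i}-1$. So $W_i$ and $Y_i$ have the stated type, and the claim follows by induction.

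Now let
$$
z_i:=\frac1{|\I|}\sum_{n\in\I}\big|T_r\cdots T_{i+1}Y_i(n)\big|\qquad(0\le i\le r),
$$
where the empty composition is the identity. By the Markov property, $z_0$ is the left side of \eqref{goal}. Each $T_i$ is an average with respect to a probability measure, so Jensen's inequality and \eqref{domination} give
$$
(T_r\cdots T_iY_{i-1})^2\le T_r\cdots T_{i+1}\big((T_iY_{i-1})^2\big)\le2^{B^i}\big(\mu_i+T_r\cdots T_{i+1}Y_i\big).
$$
Averaging over $\I$, we obtain
\begin{equation}\label{recursion}
z_{i-1}^2\le2^{B^i}(\mu_i+z_i)\qquad(1\le i\le r).
\end{equation}
To start the recursion, note that $|Y_r|\le W_r+\mu_r$ and that $W_r$ has type $(k,C_2^B)$. From \eqref{transfer}, \eqref{parameters}, \eqref{mubound}, and $|\I|\ge Q^{4k}$, we get
$$
z_r\le2\mu_r+C_2^BQ^{-2k}\le2\mu_r+Q^{-1}\le2^{-3B^r}.
$$
If $z_i\le2^{-3B^i}$, then \eqref{mubound} and \eqref{recursion} give $z_{i-1}^2\le2^{1-2B^i}\le2^{-6B^{i-1}}$. By downward induction, $z_0\le2^{-3}$, which is \eqref{goal}.
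\end{proof}

There are $B^r$ greedy levels. By Lemma~\ref{lem:level} and \eqref{parameters}, the average of the left side of \eqref{gain} over $n\in\I$ is
$$
\gg B^r\gg\frac{\log Q}{B^{13}}\ge(\log Q)\exp\big(-10.83\sqrt{\log\log Q}\,\big).
$$
For large $Q$ this implies Theorem~\ref{thm:max}.

\section{Intervals containing large oscillations}\label{sec:main}

It remains to transfer our results from $F$ to $E$. We will prove Theorem~\ref{thm:short} with $2\mathcal L(X)$ in place of $\mathcal L(X)$. The first steps are the same for Theorem~\ref{thm:meansquare}.

We may assume that $\varepsilon\le1/10$. Divide $[X,X+y]$ into subintervals of a common length between $X^{\frac12+\varepsilon}$ and $2X^{\frac12+\varepsilon}$. The mean of $E$ is at least $\overline E(X,y)$ on one of them, and at most $\overline E(X,y)$ on one of them. Also, the variance of $E$ on $[X,X+y]$ is at least the average of its variances on the subintervals. Thus it suffices to prove both estimates for an arbitrary interval $I\subset[X,2X]$ of such a length, with the mean $\overline E_I$ of $E$ over $I$ in place of $\overline E(X,y)$.

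Let $N,N+1,\dots,N+M$ be the integers $n$ for which $x_n\in I$. Then $X^{1/2}\le N\ll X^{1/2}$ and $M\asymp N^{2\varepsilon}$. Let $\kappa$ be given by Lemma~\ref{lem:approx} with $\alpha=\varepsilon$. Suppose that $Q$ is large, $Q\le N^\kappa$, and $H=2^J\le Q^{1/100}$. Put
$$
f(n):=\frac{E(x_n)}{2N},\qquad\I:=\{N,N+1,\dots,N+M-H\}.
$$
By \eqref{KB}, for $N<n\le N+M$ we have
$$
f(n)-f(n-1)=\beta(n)-1+O\big(MN^{-1}\log^3N\big).
$$
Hence Lemma~\ref{lem:approx} shows that $\rho(n):=f(n)-f(n-1)-F(n)+F(n-1)$ satisfies
\begin{equation}\label{rho}
\sum_{N<n\le N+M}\rho(n)^2\ll MQ^{-1/2}.
\end{equation}
Let $\omega(n)=\sum_{0<s<H}|\rho(n+s)|$. For $n\in\I$ and $0\le s<H$, we have
\begin{equation}\label{compare}
\big|\big(f(n+s)-f_J(n)\big)-\big(F(n+s)-F_J(n)\big)\big|\le\omega(n),
\end{equation}
and \eqref{rho} gives
\begin{equation}\label{omegabound}
\frac1{|\I|}\sum_{n\in\I}\omega(n)^2\ll H^2Q^{-1/2}\ll1.
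\end{equation}
Finally, since $\Psi$ is constant between consecutive norms,
\begin{equation}\label{between}
E(x)=2Nf(n)+O(N)\qquad(x_n\le x<x_{n+1},\ \ N\le n\le N+M).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Choose $Q$ so that $\log Q=(\log X)\exp(-\sqrt{\log\log X})$, and take $J$ from Theorem~\ref{thm:max}. Since $\log|\I|\gg\log X$, the hypothesis of that theorem holds for large $X$. Together with \eqref{compare} and \eqref{omegabound}, it yields
\begin{equation}\label{almostdone}
\max_{N\le n\le N+M}\pm f(n)\ge\pm\frac1{|\I|}\sum_{n\in\I}f_J(n)+(\log X)e^{-11.9\sqrt{\log\log X}}-O(1).
\end{equation}

We must compare the average on the right with $\overline E_I/(2N)$. The former equals $\sum_nw_1(n)f(n)$, where $w_1$ is a probability distribution on $\{N,\dots,N+M\}$ that equals $1/|\I|$ at all but $O(H)$ points and never exceeds this value. For the latter, we use \eqref{between} and the fact that $E(x)=2Nf(N)+O(N\log^3N)$ on the part of $I$ to the left of $x_N$, which has length $O(N)$. This gives
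$$
\frac{\overline E_I}{2N}=\sum_nw_2(n)f(n)+O(1),
$$
where $w_2$ is a probability distribution on the same set, equal to $(2N+O(M))/|I|$ for $N<n<N+M$ and $O(1/M)$ at the two endpoints. Consequently
$$
\sum_n|w_1(n)-w_2(n)|\ll\frac HM+\frac MN\ll\frac HM.
$$
By \eqref{Fdef} and \eqref{weil} we have $F(n)\ll Q$. With \eqref{rho}, this shows that $f(n)-f(N)\ll MQ^{-1/4}+Q\ll MQ^{-1/4}$ for $N\le n\le N+M$. Therefore
$$
\frac1{|\I|}\sum_{n\in\I}f_J(n)-\frac{\overline E_I}{2N}\ll1+HQ^{-1/4}\ll1.
$$
Insert this in \eqref{almostdone} and multiply by $2N\ge2X^{1/2}$. For large $X$, we obtain a point $x_n\in I$ with $\pm(E(x_n)-\overline E_I)\ge2X^{1/2}\mathcal L(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meansquare}]
This time take $Q=N^\kappa$, and let $J$ be the largest integer with $2^J\le Q^{1/100}$. The orthogonality of the Haar system gives
$$
\frac1H\sum_{0\le s<H}\big(F(n+s)-F_J(n)\big)^2=\sum_{j=1}^J\frac1{2^{J-j}}\sum_{0\le t<2^{J-j}}d_j(n+t2^j)^2.
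$$
Average over $n\in\I$ and keep only the terms with $j>J/2$. Since $Q^4=o(|\I|)$, Theorem~\ref{thm:moments} and \eqref{transfer} show that the result is $\gg J\gg\log X$. By \eqref{compare} and \eqref{omegabound}, the same is true of the left side with $f$ in place of $F$. That expression can only increase if we replace the mean $f_J(n)$ by $\overline E_I/(2N)$. Hence
$$
\frac1M\sum_{N\le n<N+M}\Big(f(n)-\frac{\overline E_I}{2N}\Big)^2\gg\log X.
$$
For $N\le n<N+M$, the interval $[x_n,x_{n+1})$ occupies a proportion $\asymp1/M$ of $I$. So \eqref{between} shows that the mean of $(E-\overline E_I)^2$ over $I$ is $\gg N^2\log X\ge X\log X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omega}]
Fix a smooth $w\ge0$ supported in $[1,4/3]$ with integral $1$. Since $\overline E(t,t/2)=2\int_1^{3/2}E(tu)\,du$, Lemma~\ref{lem:trace} gives
$$
\frac1X\int_0^\infty\overline E(t,t/2)\,w(t/X)\,dt\ll X^{1/2}.
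$$
For either sign, there is thus a $t\in[X,4X/3]$ with $\pm\overline E(t,t/2)\ge-O(X^{1/2})$. Apply Theorem~\ref{thm:short}, in the form just proved, to the interval $[t,3t/2]\subset[X,2X]$. It provides a point $x_\pm$ with
$$
\pm E(x_\pm)\ge2t^{1/2}\mathcal L(t)-O(X^{1/2})\ge X^{1/2}\mathcal L(X)
$$
for all large $X$.
\end{proof}

\end{document}
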